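\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\tr}{tr}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\Qbar{\overline{\mathbb{Q}}_p}
\def\calO{\mathcal{O}}
\def\Ainf{A_{\mathrm{inf}}}
\def\BdR{B_{\mathrm{dR}}}
\def\Bp{B^+_{\mathrm{dR}}}
\def\Prism{\mathbf{\Delta}}
\def\one{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[theo]{Definition}
\newtheorem{Not}[theo]{Notation}
\theoremstyle{remark}
\newtheorem{Rem}[theo]{Remark}

\title{Systems of Hermitian forms over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E/K$ be a quadratic extension of $p$-adic fields. We prove that any $r$ Hermitian forms in more than $2r$ variables over $E$ have a non-trivial common zero, and that this bound is optimal. This settles the Hermitian case of Artin's conjecture on systems of quadratic forms, for every $r$ and every $p$-adic field. It was previously known only for $r\leq 2$ or for large residue fields. We also obtain Artin's bound in every degree for forms whose arguments are twisted by distinct automorphisms. The proofs rest on a $p$-adic version of Chevalley's theorem, in which polynomials over a finite field are replaced with functions on a $p$-divisible group.
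\end{abstract}

\section{Introduction}

\subsection{The problem}

Fix a prime $p$ and an algebraic closure $\Qbar$ of $\Q_p$. We use the following conventions:
\begin{itemize}
\item A \textbf{$p$-adic field} is a finite extension $K$ of $\Q_p$ inside $\Qbar$.
\item Given a finite-dimensional $K$-vector space $V$, we set $\overline V:=V\otimes_K\Qbar$. Polynomial and multilinear maps on $V$ are extended to $\overline V$ without change of notation.
\item A system of homogeneous maps on $V$ is \textbf{isotropic} if it has a common zero in $V\smallsetminus\{0\}$, and \textbf{anisotropic} otherwise.
\end{itemize}

Artin conjectured that forms of degrees $d_1,\dots,d_r$ in $n$ variables over a $p$-adic field make an isotropic system whenever
\begin{equation}\label{artin}
n>d_1^2+\cdots+d_r^2.
\end{equation}
Ax and Kochen \cite{AK} proved this over $\Q_p$ when $p$ is large with respect to the degrees. In general it is false: Terjanian \cite{Ter} found an anisotropic quartic form in $18$ variables over $\Q_2$, and an anisotropic system of three cubic forms in $28$ variables over $\Q_2$ was given recently in \cite{Cubic}.

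For systems of quadratic forms, no counterexample is known. Denote by $\beta(r;K)$ the greatest number of variables in an anisotropic system of $r$ quadratic forms over $K$. Whether $\beta(r;K)=4r$ in all cases is a long-standing question, for which we refer to Heath-Brown's survey \cite{HB2}. The main positive results are the following ones.

\begin{theo}[Hasse, Demyanov, Birch--Lewis, Schuur, Heath-Brown]\label{known}
Let $K$ be a $p$-adic field whose residue field has $q$ elements. Then $\beta(r;K)=4r$ in each one of the following cases:
\begin{enumerate}[(a)]
\item $r\leq 2$;
\item $r=3$, $q$ is odd and $q\geq 11$;
\item $q>(2r)^r$.
\end{enumerate}
\end{theo}

See \cite{Dem} for (a), \cite{BL,Sch} for (b), and \cite{HB1} for (c). For a fixed field and large $r$, Leep \cite{Leep} and Martin \cite{Mar} have given upper bounds for $\beta(r;K)$ that are asymptotic to $2r^2$.

Now let $E/K$ be a quadratic extension. A Hermitian form $h$ on $E^n$ defines the quadratic form $x\mapsto h(x,x)$ in $2n$ variables over $K$, and by a zero of $h$ we mean a zero of that quadratic form. Hence, Artin's conjecture predicts that $r$ Hermitian forms on $E^n$ have a non-trivial common zero as soon as $n>2r$. To our knowledge, this has been established only in the cases of Theorem \ref{known}. The method behind that theorem is to find a non-singular zero over the residue field and to lift it, and it breaks down when $q$ is small compared with $r$. In this article we solve the Hermitian problem in full, by a different method.

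\subsection{Main results}

\begin{theo}\label{hermitian}
Let $E/K$ be a quadratic extension of $p$-adic fields, and $r$ be a positive integer. If $n>2r$, then every system of $r$ Hermitian forms on $E^n$ is isotropic. If $n\leq 2r$, then some such system is anisotropic.
\end{theo}

There is no assumption on $p$, on the residue field, on ramification, or on the singularities of the system.

The statement extends to all degrees, although Artin's conjecture does not. Let $L/K$ be an extension of degree $d$ and $V$ be a finite-dimensional $L$-vector space. We say that a form $F:V\to K$ of degree $d$ over $K$ is \textbf{norm-homogeneous} when
$$\forall (c,x)\in L\times V,\quad F(cx)=N_{L/K}(c)\,F(x).$$
For $d=2$, the maps $x\mapsto h(x,x)$ with $h$ Hermitian have this property.

\begin{theo}\label{normhom}
Let $L/K$ be an extension of $p$-adic fields of degree $d$. If $\dim_K V>d^2r$, then every system of $r$ norm-homogeneous forms on the $L$-vector space $V$ is isotropic. If $\dim_K V\leq d^2r$, then some such system is anisotropic.
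\end{theo}

Next, define a \textbf{twisted form of degree $d$} on $K^n$ as a map
$$x\longmapsto \sum_{j_1,\dots,j_d} a_{j_1,\dots,j_d}\;\sigma_1(x_{j_1})\cdots\sigma_d(x_{j_d}),$$
where the coefficients belong to $K$ and $\sigma_1,\dots,\sigma_d$ are \emph{pairwise distinct} automorphisms of $K$ over $\Q_p$. For those maps, Artin's bound holds exactly as he stated it.

\begin{theo}\label{twisted}
Let $K$ be a $p$-adic field. Twisted forms of degrees $d_1,\dots,d_r$ on $K^n$ make an isotropic system whenever \eqref{artin} holds. The automorphisms may vary from one form to another.
\end{theo}

All three theorems derive from one criterion, which produces a zero over $K$ from a property of the system over $\Qbar$.

\begin{Def}
Let $F:V\to U$ be a homogeneous polynomial map of positive degree between finite-dimensional $K$-vector spaces. Let $W\subset\overline V$ and $W'\subset \overline U$ be $\Qbar$-linear subspaces. We say that $F$ has \textbf{type $(W,W')$} when, for all $v\in\overline V$ and $w\in W$, there exists $w'\in W'$ such that
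$$\forall t\in\Qbar,\quad F(v+tw)=F(v)+tw'.$$
\end{Def}

We stress that $W$ and $W'$ need not be defined over $K$.

\begin{theo}[A $p$-adic Chevalley theorem]\label{main}
Let $K$ be a $p$-adic field. For $1\leq i\leq r$, let $F_i:V\to U_i$ be a homogeneous polynomial map over $K$, of degree $d_i\geq 1$ and of type $(W,W_i)$. If
$$\dim W>d_1\dim W_1+\cdots+d_r\dim W_r,$$
then the system $(F_1,\dots,F_r)$ is isotropic over $K$.
\end{theo}

For scalar-valued forms, one can take $W_i=\Qbar$. The theorem then says that a system is isotropic provided that, after a linear change of coordinates over $\Qbar$, it has degree at most $1$ in a block of more than $d_1+\cdots+d_r$ variables. In degree $2$, we obtain:

\begin{cor}\label{quadratic}
Let $Q_1,\dots,Q_r$ be quadratic forms on a finite-dimensional vector space $V$ over a $p$-adic field. If they all vanish on a common subspace of $\overline V$ of dimension greater than $2r$, then they have a non-trivial common zero in $V$.
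\end{cor}

We do not settle Artin's conjecture for arbitrary systems of quadratic forms. A general system in $4r+1$ variables does not satisfy the assumption of Corollary \ref{quadratic}, and for arbitrary systems our criterion only gives $\beta(r;K)\leq r^2+3r$ (Corollary \ref{beta}).

\subsection{Main strategy}

Chevalley's proof \cite{Che} over a finite field has two steps. The indicator function of the zero set of a system is a polynomial of small degree, whereas the indicator function of the origin has large degree. We follow the same pattern on a $\Z_p$-lattice $T$, with divisibility by $p$ in the role of the degree.

Take $K=\Q_p$ and consider quadratic forms $Q_1,\dots,Q_r$ on $T$ that vanish on a subspace $W$ of $T\otimes\Qbar$, of dimension $w$. By a theorem of Scholze and Weinstein \cite[Theorem B]{SW1}, $T$ is the Tate module of a $p$-divisible group $G$ with Lie algebra given by $W$, over the ring of integers of the completion of $\Qbar$. The regular functions on the group schemes $G[p^m]$ form a ring $A(G)$ of locally constant functions on $T$. This ring has two properties.
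\begin{itemize}
\item If $f\in A(G)$ vanishes outside of $p^kT$, then $p^{kw}$ divides $f(0)$.
\item As $Q_i$ vanishes on $W$, its polar form comes from a homomorphism from $G$ to its Cartier dual. After $Q_i$ is rescaled, the Weil pairing shows that $\lambda\mapsto\zeta^{Q_i(\lambda)}$ belongs to $A(G)$ for every root of unity $\zeta$ of $p$-power order.
\end{itemize}
By summing over $\zeta$ and multiplying over $i$, we find in $A(G)$ the function that equals $p^{mr}$ on the common zeros of the $Q_i$ modulo $p^m$, and $0$ elsewhere. If the system is anisotropic and $m=2k+O(1)$, then this function vanishes outside of $p^kT$. Hence $kw\leq 2kr+O(1)$, and so $w\leq 2r$. In higher degree, we replace the Weil pairing with a multilinear map obtained from Dieudonn\'e theory.

Several ingredients have a history. Valuations of sums of $p$-power roots of unity are a known substitute for the polynomial method modulo $p^m$; see Arsovski's solution of the $p$-adic Kakeya problem \cite{Ars}, and Olson's earlier group ring argument \cite{Ols}. The link between $p$-divisible groups and function spaces on lattices underlies $p$-adic Fourier theory \cite{ST,KS}. Multilinear morphisms of $p$-divisible groups were studied by Hedayatzadeh \cite{Hed}. Finally, Lemmas \ref{upper} and \ref{lower} are variants of the classical computation of the different of $G[p^m]$ \cite{Tate}. We have not seen these tools applied to the isotropy of forms.

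\subsection{Structure of the article}

Section \ref{tools} contains the divisibility properties of $A(G)$ and the statements that we borrow from Dieudonn\'e theory. In Section \ref{pullback}, we show that these rings are stable under composition with maps of the right type. Theorem \ref{main} is proved in Section \ref{proofmain}. The other theorems, followed by some corollaries, are derived in Section \ref{applications}.

\section{Main technical tools}\label{tools}

We denote by $C$ the completion of $\Qbar$, by $\calO$ its ring of integers, and by $\one_X$ the indicator function of a set $X$.

\subsection{The ring of functions of a $p$-divisible group}

Let $G$ be a $p$-divisible group over $\calO$, with height $h$, dimension $w$ and Tate module $T$. For $m\geq 1$, denote by $A_m=A_m(G)$ the coordinate ring of $G[p^m]$. We shall use the following standard facts.
\begin{itemize}
\item The $\calO$-module $A_m$ is free of rank $p^{mh}$, and $A_m[1/p]$ is the algebra of all maps from $G[p^m](\calO)=T/p^mT$ to $C$. Thus, we can view $A_m$ as a ring of maps from $T$ to $\calO$ that are constant on the cosets of $p^mT$.
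\item For $k\leq m$, the morphism $p^{m-k}:G[p^m]\to G[p^k]$ is finite and locally free. It induces an inclusion $A_k\subset A_m$ of rings of maps on $T$, and $A_m$ is a finitely generated projective $A_k$-module.
\item The ideal $I_m:=\{f\in A_m : f(0)=0\}$ satisfies $I_m/I_m^2\simeq(\calO/p^m\calO)^w$.
\item The Cartier dual $G^D$ has dimension $h-w$.
\end{itemize}
We set $A(G):=\bigcup_m A_m$.

Note that for every $\lambda\in T\smallsetminus p^mT$, some element of $I_m$ does not vanish at $\lambda$. Hence, the elements of $A_m$ that are annihilated by $I_m$ are exactly those that vanish outside of $p^mT$.

\begin{lemma}\label{upper}
For all $m\geq 1$, the function $p^{mw}\one_{p^mT}$ belongs to $A_m$.
\end{lemma}

\begin{proof}
Both $A_m$ and $I_m$ are finite free $\calO$-modules, so $I_m$ is a finitely presented $A_m$-module. Let $J$ be its zeroth Fitting ideal. Then $JI_m=0$. Fitting ideals commute with base change, and so the image of $J$ in $A_m/I_m=\calO$ is the zeroth Fitting ideal of $I_m/I_m^2$, that is $p^{mw}\calO$. Thus, some $f\in J$ satisfies $f(0)=p^{mw}$. As $fI_m=0$, we have $f=p^{mw}\one_{p^mT}$.
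\end{proof}

The next lemma shows that the exponent is optimal, even when functions of higher level are allowed.

\begin{lemma}\label{lower}
Let $k\geq 1$, and let $f\in A(G)$ vanish outside of $p^kT$. Then $f(0)\in p^{kw}\calO$.
\end{lemma}

\begin{proof}
Assume first that $f\in A_k$, so that $f=f(0)\one_{p^kT}$. By Cartier duality, $A_k(G^D)=\Hom_\calO(A_k,\calO)$. The points of $G^D[p^k]$ are the characters $\chi$ of $T/p^kT$, which belong to $A_k$, and the value of $\nu\in A_k(G^D)$ at the point $\chi$ is $\nu(\chi)$. By Lemma \ref{upper} applied to $G^D$, there is a linear form $\nu:A_k\to\calO$ such that $\nu(1)=p^{k(h-w)}$ and $\nu(\chi)=0$ for all $\chi\neq 1$. Since $\one_{p^kT}=p^{-kh}\sum_\chi\chi$, we obtain
$$p^{-kw}f(0)=\nu(f)\in\calO.$$

In the general case, choose $m\geq k$ such that $f\in A_m$. As $A_m$ is finitely generated and projective over $A_k$, there are finitely many elements $b_j\in A_m$ and $A_k$-linear maps $\ell_j:A_m\to A_k$ such that $f=\sum_j\ell_j(f)\,b_j$. The elements of $I_k$ vanish on $p^kT$, whence $I_kf=0$, and therefore $I_k\,\ell_j(f)=0$ for all $j$. By the first case, $p^{kw}$ divides each $\ell_j(f)(0)$. Evaluating $\sum_j\ell_j(f)\,b_j$ at $0$ completes the proof.
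\end{proof}

\subsection{The completed ring}

Denote by $\widehat A$ the $p$-adic completion of $A:=A(G)$. Since $A$ is a ring of maps from $T$ to $\calO$, it is $p$-torsion-free and $p$-adically separated. Hence $\widehat A$ is $p$-torsion-free, it includes $A$, and
\begin{equation}\label{saturated}
\widehat A\cap A[1/p]=A.
\end{equation}

\begin{lemma}\label{idempotent}
Every idempotent of $\widehat A[1/p]$ belongs to $A[1/p]$.
\end{lemma}

\begin{proof}
Let $e$ be such an idempotent, and choose $s\geq 0$ such that $p^se\in\widehat A$. Choose $e_0\in A[1/p]$ such that $e-e_0\in p^{2s+1}\widehat A$. Then $p^se_0\in\widehat A$ and
$$e_0^2-e_0=(e_0-e)(e_0+e-1)\in p^{s+1}\widehat A.$$
By \eqref{saturated}, there is an integer $m$ such that $p^se_0\in A_m$ and $e_0^2-e_0\in p^{s+1}A_m$. Define $e_{j+1}:=3e_j^2-2e_j^3$ and $\delta_j:=e_j^2-e_j$. Then
$$e_{j+1}-e_j=\delta_j(1-2e_j)\quad\text{and}\quad\delta_{j+1}=\delta_j^2(4\delta_j-3).$$
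By induction, $p^se_j\in A_m$ and $\delta_j\in p^{2^j(s+1)}A_m$. Therefore $(e_j)$ converges in $A_m[1/p]$ to an idempotent $e'$ such that $e'-e_0\in pA_m$. Now $e-e'$ belongs to $p\widehat A$, and it equals its own cube because it is a difference of commuting idempotents. Hence $e=e'$.
\end{proof}

Recall from \cite[Section 4]{BMS2} that a $p$-complete and $p$-torsion-free $\calO$-algebra $R$ is \emph{quasi-regular semiperfectoid} if it is quasi-syntomic and the Frobenius map of $R/pR$ is surjective. The ring $\calO$ is an example.

\begin{lemma}\label{qrsp}
The ring $\widehat A$ is quasi-regular semiperfectoid.
\end{lemma}

\begin{proof}
Finite locally free group schemes are local complete intersections over their base. So each $A_m$ is quasi-syntomic, and this property passes to the $p$-completion of their union. Next, over $\calO/p\calO$, multiplication by $p$ on $G$ factors through the relative Frobenius morphism. Hence, the image of $A_m$ in $A_{m+1}/pA_{m+1}$ consists of linear combinations of $p$-th powers with coefficients in $\calO/p\calO$. These combinations are $p$-th powers, since every element of $\calO/p\calO$ is one.
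\end{proof}

\subsection{Results from Dieudonn\'e theory}

Let $\Ainf=W(\calO^\flat)$ be Fontaine's ring, with its Frobenius $\varphi$, and let $\xi$ generate the kernel of $\theta:\Ainf\to\calO$. The de Rham period ring $\Bp$ is a complete discrete valuation ring with uniformizer $\xi$, residue field $C$ and fraction field $\BdR$. By Hensel's lemma, it is canonically a $\Qbar$-algebra.

A \textbf{Breuil--Kisin--Fargues module} is a finite free $\Ainf$-module $N$ together with a $\varphi$-semilinear bijection $\varphi:N[1/\xi]\to N[1/\varphi(\xi)]$. A \textbf{pair} $(T,\Xi)$ consists of a finite free $\Z_p$-module $T$ and of a $\Bp$-lattice $\Xi$ in $T\otimes\BdR$. A morphism of pairs $(T,\Xi)\to(T',\Xi')$ is a $\Z_p$-linear map $T\to T'$ whose $\BdR$-linear extension maps $\Xi$ into $\Xi'$.

\begin{theo}[Fargues; see {\cite[Theorem 4.28]{BMS1}, \cite[Theorem 14.1.1]{SW2}}]\label{fargues}
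The functor
$$N\longmapsto\Bigl(\bigl(N\otimes_{\Ainf}W(C^\flat)\bigr)^{\varphi=1},\;N\otimes_{\Ainf}\Bp\Bigr)$$
is an equivalence from Breuil--Kisin--Fargues modules to pairs. It is compatible with tensor products.
\end{theo}

To a quasi-regular semiperfectoid $\calO$-algebra $R$, prismatic theory attaches functorially an $\Ainf$-algebra $\Prism_R$ with a compatible Frobenius endomorphism $\varphi$, and $\Prism_\calO=\Ainf$. For a $p$-divisible group $G$ over $\calO$, set
$$T_pG(R):=\Hom_R(\Q_p/\Z_p,G_R)=\varprojlim_m G[p^m](R).$$
This is the set of all $\calO$-algebra homomorphisms from $A(G)$ to $R$.

\begin{theo}[Scholze--Weinstein; Ansch\"utz--Le Bras]\label{dieudonne}
Let $(T,\Xi)$ be a pair such that
$$T\otimes\Bp\subset\Xi\subset\xi^{-1}(T\otimes\Bp).$$
Let $N$ be the corresponding module and $M:=\Hom_{\Ainf}(N,\Ainf)$ be its dual. Then $M$ is stable under $\varphi$, and there is a $p$-divisible group $G$ over $\calO$ with the following properties.
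\begin{enumerate}[(a)]
\item The height of $G$ is the rank of $T$, and its dimension is $\dim_C\Xi/(T\otimes\Bp)$.
\item For every quasi-regular semiperfectoid $\calO$-algebra $R$, there is an isomorphism of $\Z_p$-modules, functorial in $R$,
$$T_pG(R)\simeq\Hom_\varphi(M,\Prism_R).$$
Here the right-hand side consists of the $\Ainf$-linear maps that commute with $\varphi$.
\end{enumerate}
\end{theo}

The group $G$ and point (a) are given by \cite[Theorem 14.4.1]{SW2}. By \cite[Section 4.3]{ALB}, $M$ is the prismatic Dieudonn\'e module of $G$. Point (b) is the full faithfulness in the main theorem of \cite{ALB} (Theorem 4.74 there), applied to $G_R$ and to $\Q_p/\Z_p$, whose modules are $M\otimes_{\Ainf}\Prism_R$ and $\Prism_R$. These results hold for every prime $p$.

\begin{Rem}\label{tatemodule}
For $R=\calO$, point (b) identifies the Tate module of $G$ with $N^{\varphi=1}$. This is a submodule of $T$, and it has full rank by (a). It is saturated in $T$ because $\Ainf\cap pW(C^\flat)=p\Ainf$. Hence $N^{\varphi=1}=T$. From now on, we identify the Tate module of $G$ with $T$ in this way.
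\end{Rem}

\begin{Not}
Let $T$ be a finite free $\Z_p$-module and $W$ be a $\Qbar$-linear subspace of $T\otimes\Qbar$. We set
$$\Xi(W):=T\otimes\Bp+\xi^{-1}\bigl(W\otimes_{\Qbar}\Bp\bigr).$$
We denote by $G(T,W)$ the $p$-divisible group that Theorem \ref{dieudonne} attaches to $(T,\Xi(W))$. It has Tate module $T$ and dimension $\dim W$. We write $A(T,W)$ for its ring of functions.
\end{Not}

\section{Composition with a polynomial map}\label{pullback}

\begin{prop}\label{composition}
Let $T$ and $T'$ be finite free $\Z_p$-modules, and let $W\subset T\otimes\Qbar$ and $W'\subset T'\otimes\Qbar$ be subspaces. Let $d\geq 1$, and let $B:T^d\to T'$ be a multilinear map whose extension to $\Qbar$ satisfies the following conditions:
\begin{enumerate}[(i)]
\item $B(v_1,\dots,v_d)\in W'$ whenever one of the arguments belongs to $W$;
\item $B(v_1,\dots,v_d)=0$ whenever two of the arguments belong to $W$.
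\end{enumerate}
Then, for all $g\in A(T',W')$, the function $\lambda\mapsto g\bigl(B(\lambda,\dots,\lambda)\bigr)$ belongs to $A(T,W)$.
\end{prop}

\begin{proof}
Set $G:=G(T,W)$ and $G':=G(T',W')$. Denote by $N,N'$ their Breuil--Kisin--Fargues modules, and by $M,M'$ the dual modules.

\medskip
\noindent\textbf{Step 1: $B$ induces a morphism of modules.}
The $\Bp$-module $\Xi(W)$ is generated by the elements of $T$ and by the vectors $\xi^{-1}w$ with $w\in W$. Apply $B$ to $d$ such generators. If none has the second form, then the result lies in $T'$. If exactly one has the second form, then the result lies in $\xi^{-1}W'$ by (i). If at least two have the second form, then the result is zero by (ii).

Thus, $B$ defines a morphism of pairs
$$\bigl(T^{\otimes d},\Xi(W)^{\otimes d}\bigr)\longrightarrow\bigl(T',\Xi(W')\bigr).$$
By Theorem \ref{fargues}, it is induced by a morphism $b:N^{\otimes d}\to N'$. The transpose $b^\vee:M'\to M^{\otimes d}$ commutes with $\varphi$.

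\medskip
\noindent\textbf{Step 2: $B$ induces a map on points.}
Let $R$ be a quasi-regular semiperfectoid $\calO$-algebra and $x\in\Hom_\varphi(M,\Prism_R)$. The map
$$x^{\otimes d}:M^{\otimes d}\to\Prism_R,\qquad \mu_1\otimes\cdots\otimes\mu_d\mapsto x(\mu_1)\cdots x(\mu_d)$$
is $\Ainf$-linear and commutes with $\varphi$. Hence $x^{\otimes d}\circ b^\vee\in\Hom_\varphi(M',\Prism_R)$. By Theorem \ref{dieudonne}, we have defined a map
$$\Phi_R:T_pG(R)\longrightarrow T_pG'(R)$$
that is functorial in $R$. For $R=\calO$ and $\lambda\in T=N^{\varphi=1}$, Remark \ref{tatemodule} gives
$$\Phi_\calO(\lambda)=b(\lambda\otimes\cdots\otimes\lambda)=B(\lambda,\dots,\lambda).$$

\medskip
\noindent\textbf{Step 3: The universal point.}
Write $A:=A(G)$. By Lemma \ref{qrsp}, we can take $R=\widehat A$. The inclusion $A\subset\widehat A$ is a point $u\in T_pG(\widehat A)$, and $\Phi_{\widehat A}(u)$ is an $\calO$-algebra homomorphism
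$$\psi:A(G')\longrightarrow\widehat A.$$
For $\lambda\in T$, evaluation at $\lambda$ extends to a homomorphism $\varepsilon_\lambda:\widehat A\to\calO$, which sends the point $u$ to the point $\lambda$. By functoriality,
\begin{equation}\label{values}
\forall g\in A(G'),\quad\varepsilon_\lambda\bigl(\psi(g)\bigr)=g\bigl(B(\lambda,\dots,\lambda)\bigr).
\end{equation}

Finally, let $g\in A(G')$. Being locally constant, $g$ is a $C$-linear combination of idempotents of $A(G')[1/p]$. Lemma \ref{idempotent} then shows that $\psi(g)\in A[1/p]$, and hence $\psi(g)\in A$ by \eqref{saturated}. By \eqref{values}, this element of $A$ is the required function.
\end{proof}

\section{Proof of the $p$-adic Chevalley theorem}\label{proofmain}

Let $F_1,\dots,F_r$ be as in Theorem \ref{main}, and set $w:=\dim W$ and $w_i:=\dim W_i$. We assume that the system is anisotropic, and we prove that $w\leq\sum_i d_iw_i$.

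\subsection{Reduction to multilinear maps over $\Q_p$}

Let $B_i:V^{d_i}\to U_i$ be the symmetric multilinear map such that $F_i(v)=B_i(v,\dots,v)$. Let $v\in\overline V$ and $z\in W$. By looking at the coefficients of $t$ and $t^2$ in $F_i(v+tz)$, we find
$$B_i(z,v,\dots,v)\in W_i,\qquad\text{and}\qquad B_i(z,z,v,\dots,v)=0\ \text{ if $d_i\geq 2$}.$$
We are in characteristic $0$, so we can polarize in $v$ and in $z$. It follows that $B_i$ satisfies conditions (i) and (ii) of Proposition \ref{composition} with respect to $W$ and $W_i$.

Now, view $V$ and the $U_i$ as vector spaces over $\Q_p$. We have
$$V\otimes_{\Q_p}\Qbar=\bigoplus_{\tau}V\otimes_{K,\tau}\Qbar,$$
where $\tau$ ranges over the $\Q_p$-embeddings of $K$ into $\Qbar$. The same holds for $U_i$, and $B_i$ acts componentwise. Extend each $\tau$ to an automorphism $\widetilde\tau$ of $\Qbar$. Then $1\otimes\widetilde\tau$ is a semilinear bijection from $\overline V$ onto the $\tau$-component, and likewise for $\overline{U_i}$, and these bijections commute with $B_i$. Denote by $W^\tau$ and $W_i^\tau$ the images of $W$ and $W_i$. Conditions (i) and (ii) hold for $\bigoplus_\tau W^\tau$ and $\bigoplus_\tau W_i^\tau$, whose dimensions are $[K:\Q_p]\,w$ and $[K:\Q_p]\,w_i$.

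Both sides of the claimed inequality have been multiplied by the same factor. Therefore, we can assume that $K=\Q_p$.

\subsection{The divisibility argument}

Choose a $\Z_p$-lattice $T$ in $V$, and then lattices $T_i$ in $U_i$ that are large enough to have $B_i(T^{d_i})\subset T_i$. The set $T\smallsetminus pT$ is compact and contains no common zero of the $F_i$. Hence, there is an integer $c\geq 0$ such that
\begin{equation}\label{depth}
\forall\lambda\in T\smallsetminus pT,\ \exists i\in\{1,\dots,r\}:\quad F_i(\lambda)\notin p^cT_i.
\end{equation}

Let $k\geq 1$, and set $m_i:=d_ik+c$. By Lemma \ref{upper}, the function
$$g_i:=p^{m_iw_i}\,\one_{p^{m_i}T_i}$$
belongs to $A(T_i,W_i)$. By Proposition \ref{composition}, the product
$$f:=\prod_{i=1}^r g_i\circ F_i$$
belongs to $A(T,W)$.

Let $\lambda\in T\smallsetminus p^kT$, and write $\lambda=p^j\lambda'$ with $j<k$ and $\lambda'\in T\smallsetminus pT$. By \eqref{depth}, there is an index $i$ such that $F_i(\lambda)=p^{d_ij}F_i(\lambda')$ lies outside of $p^{d_ij+c}T_i$, and hence outside of $p^{m_i}T_i$. Thus $f(\lambda)=0$.

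We can therefore apply Lemma \ref{lower} to $f$. As $f(0)=p^{\sum_i m_iw_i}$ and $G(T,W)$ has dimension $w$, we obtain
$$kw\leq\sum_{i=1}^r(d_ik+c)\,w_i.$$
Dividing by $k$ and letting $k$ tend to infinity yields $w\leq\sum_i d_iw_i$. This completes the proof of Theorem \ref{main}.

\section{Hermitian forms and their analogues in higher degree}\label{applications}

\subsection{Proof of Theorems \ref{hermitian} and \ref{normhom}}

Let $L/K$ have degree $d$, and let $V$ be an $L$-vector space of dimension $n$, so that $\dim_KV=dn$. The algebra $L\otimes_K\Qbar$ is a product of $d$ copies of $\Qbar$. Accordingly,
$$\overline V=V_1\oplus\cdots\oplus V_d,\qquad\text{with }\dim V_j=n\text{ for all $j$}.$$
Let $F$ be a norm-homogeneous form on $V$. The identity $F(cx)=N_{L/K}(c)F(x)$ is polynomial over the infinite field $K$, so it remains true over $\Qbar$. There, it reads
$$F(c_1v_1+\cdots+c_dv_d)=c_1\cdots c_d\;F(v_1+\cdots+v_d)\qquad(c_j\in\Qbar,\ v_j\in V_j).$$
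Thus, $F$ is linear with respect to the $V_1$-component of its argument, and so it has type $(V_1,\Qbar)$. By Theorem \ref{main}, any $r$ such forms make an isotropic system if $n>dr$, that is if $\dim_KV>d^2r$.

For optimality, let $D$ be a central division algebra of degree $d$ over $K$. By local class field theory, $D$ exists and $L$ embeds into it. View $D$ as a left $L$-vector space, of dimension $d$. The reduced norm is anisotropic, and $\Nrd(cx)=N_{L/K}(c)\Nrd(x)$ for all $c\in L$. Hence, the $r$ forms
$$(x_1,\dots,x_r)\longmapsto\Nrd(x_i)$$
are norm-homogeneous on $D^r$ and make an anisotropic system. So do their restrictions to any $L$-linear subspace. This proves Theorem \ref{normhom}.

The first statement of Theorem \ref{hermitian} is a special case. For the second one, choose $a\in K^\times$ that is not a norm from $E$. The $r$ Hermitian forms
$$N_{E/K}(x_{2i-1})-a\,N_{E/K}(x_{2i})\qquad(1\leq i\leq r)$$
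make an anisotropic system on $E^{2r}$, and on each of its subspaces.

\subsection{Proof of Theorem \ref{twisted}}

We apply Theorem \ref{main} over $\Q_p$, with $V=K^n$ and $U_i=K$. The spaces $\overline V$ and $\overline{U_i}$ split into components indexed by the embeddings $\tau:K\to\Qbar$. These components have dimension $n$ and $1$, respectively. Write $x^\tau$ for the $\tau$-component of $x\in\overline V$. Let $\iota$ be the inclusion of $K$ into $\Qbar$, and take for $W$ the $\iota$-component of $\overline V$.

Let $F$ be a twisted form of degree $d$, with automorphisms $\sigma_1,\dots,\sigma_d$. Its $\tau$-component is
$$x\longmapsto\sum_{j_1,\dots,j_d}\tau(a_{j_1,\dots,j_d})\;x^{\tau\sigma_1}_{j_1}\cdots x^{\tau\sigma_d}_{j_d}.$$
The embeddings $\tau\sigma_1,\dots,\tau\sigma_d$ are pairwise distinct, so this polynomial has degree at most $1$ in $x^\iota$. Moreover, it does not involve $x^\iota$ unless $\tau$ is one of the $d$ embeddings $\iota\sigma_j^{-1}$. Hence, $F$ has type $(W,W')$, where $W'$ is the sum of the $d$ corresponding components.

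Thus, in Theorem \ref{main} we can take $\dim W=n$ and $\dim W_i=d_i$ for all $i$. Its assumption is then precisely \eqref{artin}.

\subsection{Some corollaries}

A quadratic form $Q$ that vanishes on $W$ has type $(W,\Qbar)$, since the coefficient of $t^2$ in $Q(v+tw)$ is $Q(w)$. Hence, Corollary \ref{quadratic} follows from Theorem \ref{main}. The anisotropic Hermitian system on $E^{2r}$ above vanishes on the $2r$-dimensional space $V_1$, so the bound in that corollary is optimal too. For arbitrary systems, we deduce the following estimate.

\begin{cor}\label{beta}
For every $p$-adic field $K$ and all $r\geq 1$, one has $\beta(r;K)\leq r^2+3r$.
\end{cor}

\begin{proof}
By Theorem \ref{known}, we can assume that $r\geq 2$. Over an algebraically closed field, any $r$ quadrics of $\mathbb P^N$ include a common linear subspace of dimension $k$ provided that
$$(k+1)(N-k)\geq r\binom{k+2}{2}\quad\text{and}\quad N\geq 2k+r;$$
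see \cite[Th\'eor\`eme 2.1]{DM}. For $k=2r$, both conditions hold if $N\geq r^2+3r$. Hence, Corollary \ref{quadratic} applies to every system in more than $r^2+3r$ variables.
\end{proof}

Theorem \ref{hermitian} also has a dual form, which deals with spaces of matrices.

\begin{cor}
Let $E/K$ be a quadratic extension of $p$-adic fields. The greatest dimension for a $K$-linear space of $n$ by $n$ Hermitian matrices over $E$ that contains no matrix of rank $1$ is $n^2-\lceil n/2\rceil$.
\end{cor}

\begin{proof}
The Hermitian matrices form a $K$-vector space of dimension $n^2$, on which $(H,X)\mapsto\tr(HX)$ is a non-degenerate bilinear form. Hence, the subspaces of codimension at most $r$ are the orthogonal complements of the families $(H_1,\dots,H_r)$. The Hermitian matrices of rank $1$ are the matrices $c\,xx^*$ with $c\in K^\times$ and $x\in E^n\smallsetminus\{0\}$, and $\tr(H_i\,xx^*)=x^*H_ix$. So the subspace contains none of them if and only if the system defined by $H_1,\dots,H_r$ is anisotropic. By Theorem \ref{hermitian}, such a system exists if and only if $r\geq n/2$.
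\end{proof}

Finally, as our bound is linear in $r$, the classical counting argument of Tsen and Lang carries it over to rational function fields. For $r\leq 2$, the result below already follows from Leep's theorem on the $u$-invariant of those fields \cite{Leep2}; see also \cite{HB2}.

\begin{cor}
Let $E/K$ be a quadratic extension of $p$-adic fields. The greatest number of variables in an anisotropic system of $r$ Hermitian forms for the extension $E(t_1,\dots,t_k)/K(t_1,\dots,t_k)$ is $2^{k+1}r$.
\end{cor}

\begin{proof}
Let $h_1,\dots,h_r$ be such forms in $n>2^{k+1}r$ variables. After scaling, their coefficients are polynomials of total degree at most some integer $\delta$. Let $x$ range over the vectors of $E[t_1,\dots,t_k]^n$ of total degree at most $e$. These make an $E$-vector space of dimension $n\binom{e+k}{k}$. The coefficients of the polynomials $h_i(x,x)$ are Hermitian forms on that space, and there are at most $r\binom{2e+\delta+k}{k}$ of them. The ratio of the first number to the second one tends to $n/(2^kr)>2$ as $e$ tends to infinity. For large $e$, Theorem \ref{hermitian} yields a non-trivial common zero.

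Conversely, if a Hermitian form $h$ is anisotropic over $E(t_1,\dots,t_{j-1})$, then $h\perp t_jh$ is anisotropic over $E(t_1,\dots,t_j)$. Indeed, the non-zero values of $h$ have even $t_j$-adic valuation. Starting from an anisotropic binary form over $E$, we obtain an anisotropic form in $2^{k+1}$ variables. It remains to take $r$ copies of it in disjoint sets of variables.
\end{proof}

\end{document}
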